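\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\im}{\operatorname{Im}}

\title{Finitely valued random potentials with bounded density of states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that, in every dimension, there are finitely supported single-site laws for which the Anderson model on $\Z^d$ has a Lipschitz integrated density of states on the whole real line. The result applies to every law on the grid $N^{-1}\Z$ that obeys a Frostman bound down to the mesh, once $N$ exceeds a constant. In particular, for each rational $\lambda>0$, it applies to the uniform law on sufficiently many equally spaced points of $[0,\lambda]$. No localization is assumed. As applications, we obtain a Wegner estimate that is linear in the volume and in the length of the interval, up to an almost exponentially small error, and a weak $L^1$ bound for the Green function. The two-valued case is not covered.
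\end{abstract}
\tableofcontents

\section{Introduction}

The density of states of a random Schr\"odinger operator usually borrows its regularity from the potential. Wegner's estimate \cite{W} turns a bounded single-site density into a Lipschitz integrated density of states, and other moduli of continuity are inherited in the same way \cite{CHK}. If the potential takes finitely many values, there is nothing to borrow. Any regularity must then come from the nonlinear way in which the operator combines many sites. The general result is the log-H\"older continuity of Craig and Simon \cite{CS}, which holds for all bounded ergodic potentials.

Much more is known in one dimension. The integrated density of states is H\"older continuous \cite{LP,CKM,SVW}, although by an argument of Halperin it need not be Lipschitz \cite{ST}. Bourgain \cite{B14} used expansion in $\SL_2(\R)$ to show that the Bernoulli model has a smooth density of states inside the band for a class of small algebraic couplings. He had earlier treated H\"older continuous laws \cite{B12}, and Li, Pham, Pham and Shen \cite{LPPS} recently derived spectral averaging for Jacobi operators with singular Frostman laws from nonlinear expansion.

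For $d\ge2$, localization of the Bernoulli model near the spectral edge was proved by Ding and Smart \cite{DS}, Li and Zhang \cite{LZ}, and Li, Liu and Zhang \cite{LLZ}, using weak forms of the Wegner estimate. Closest to our setting is the work of Imbrie \cite{I} on the uniform law on $N$ equally spaced points. For each large $p$, he obtains the modulus of continuity $|\log\delta|^{-p}$ when $N$ is large and the hopping is then taken small. As far as we know, the literature contains no finitely supported law for which the integrated density of states on $\Z^d$, $d\ge2$, is shown to be H\"older continuous on the whole line. We prove Lipschitz continuity for a large class of such laws.

We are motivated in part by the recent paper of Iosevich, Pham, Quan, Senger and Xue \cite{IPQSX} on quantized Frostman random variables. There, nonlinear operations increase the entropy of such variables, the increase is iterated with the help of an $L^2$ Fourier estimate, and the argument is run on classes whose labels cost only a logarithm. Our argument has a loosely similar outline, with the Green function as the nonlinear output. The theorems of \cite{IPQSX} are not invoked, because we need the growth step in a noncommutative form.

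\subsection{Frostman laws on a grid and the density of states}

Logarithms are to base two. We fix an integer $d\ge1$ and numbers $0<s\le1$ and $K,R\ge1$. For an integer $N\ge1$, let $\mathcal M_N$ be the set of probability measures $\mu$ supported in $N^{-1}\Z\cap[-R,R]$ such that
\begin{equation}\label{eq:frostman}
\mu(I)\le K|I|^s\quad\text{for every interval }I\text{ with }|I|\ge N^{-1}.
\end{equation}
These laws have at most $2RN+1$ atoms. If $X$ is a bounded Frostman variable of exponent $s$, then, for suitable $K$ and $R$, the law of its quantization $N^{-1}\lfloor NX\rfloor$ belongs to $\mathcal M_N$ for every $N$. Constants denoted by $C$ and $c$, and the meaning of ``$N$ large'', depend only on $d,s,K,R$ unless we say otherwise.

Let $A$ be the adjacency operator of $\Z^d$, let the variables $V_x$ be independent with law $\mu$, and set $H=A+V$ on $\ell^2(\Z^d)$. The density of states measure is
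$$\mathcal N(I)=\E\langle\delta_0,1_I(H)\delta_0\rangle,$$
and the integrated density of states is its distribution function.

\begin{theorem}\label{thm:main}
There are $N_0$ and $C$ such that, for every $N\ge N_0$ and every $\mu\in\mathcal M_N$,
$$\mathcal N(I)\le C|I|\quad\text{for every interval }I\subset\R.$$
\end{theorem}

The law is fixed while $|I|$ tends to zero, so the content of the theorem lies at scales far below the mesh $N^{-1}$. The basic example is the following.

\begin{corollary}\label{cor:uniform}
Let $d\ge1$ and let $\lambda>0$ be rational. There is $n_0(d,\lambda)$ such that, for every $n\ge n_0$, the Anderson model on $\Z^d$ with the uniform law on $\{0,\frac\lambda n,\frac{2\lambda}n,\dots,\lambda\}$ has a bounded density of states.
\end{corollary}

This is the model of \cite{I} with the parameters chosen in the opposite order: the disorder is fixed first, and it may be weak. Some lower bound on $N$ is needed in Theorem~\ref{thm:main}, since for $d=1$ a Bernoulli law with widely separated values gives an integrated density of states that is not Lipschitz \cite{ST}. We do not compute $N_0$.

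\subsection{A local estimate for the Green function}

Theorem~\ref{thm:main} follows from a bound in finite volume that tolerates an arbitrary bounded background. Let $B_r(x)$ be the lattice cube of radius $r$ centered at $x$. For a finite set $\Lambda\subset\Z^d$, or a torus $\Lambda=(\Z/L\Z)^d$, and for a function $U:\Lambda\to\C$ with $\im U\le0$, we write
$$H_\Lambda=A_\Lambda+U+V\quad\text{and}\quad G_\Lambda(x,x;z)=\langle\delta_x,(H_\Lambda-z)^{-1}\delta_x\rangle,$$
where $A_\Lambda$ is the adjacency matrix of $\Lambda$ and $\im z>0$.

\begin{theorem}\label{thm:local}
There are $N_0$ and $C$ with the following property. Let $N\ge N_0$, $\mu\in\mathcal M_N$ and $0<\eta\le1$, and set
$$\ell=\log\frac2\eta\quad\text{and}\quad r=\lceil C\ell\log(2\ell)\rceil.$$
Let $\Lambda$ be a finite set containing $B_r(x)$ or a torus of side at least $2r+2$, and let $U$ be deterministic, with $|U|\le R$ and $\im U\le0$. Then, for every $E\in\R$,
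\begin{equation}\label{eq:local}
\bigl|\E\bigl[G_\Lambda(x,x;E+i\eta)\bigm|V_y,\ y\notin B_r(x)\bigr]\bigr|\le C.
\end{equation}
\end{theorem}

The radius has to grow as $\eta\to0$, because the eigenvalues of a fixed finite system have atomic laws.

\subsection{Main ideas and outline of the proofs}

We write the Green function as a determinant times a Gaussian integral over a complex field $(\phi_x)$. Averaging over $V_x$ produces the multiplier $\widehat\mu(|\phi_x|^2)$, and each lattice edge produces a Fourier kernel. This is the bosonic half of the supersymmetric formalism used in one dimension by Campanino and Klein \cite{CK}. For our laws, $\widehat\mu$ is periodic, so a single site gives no decay at large fields.

Two adjacent sites do give a gain. Proposition~\ref{prop:up} shows that the operator $\widehat\mu(|\phi|^2)\mathcal F\widehat\mu(|\phi|^2)$ has norm $O(t^{-c})$ on the whole region $|\phi|^2\ge t$, for every $t\le N$. Operators of this kind were studied by Shubin, Vakilian and Wolff \cite{SVW}. We regard this one as the average of a representation of $\SL_2(\R)$ over a product of two random shears, and we iterate entropy growth until a Fourier estimate applies. In a group, this is the scheme of Bourgain and Gamburd \cite{BG} and Bourgain and Yehudayoff \cite{BY}. Below the mesh, the Frostman condition says nothing, and the nonconcentration needed to start the iteration comes from a $p$-adic ping-pong argument in the spirit of Tits \cite{T}.

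The main difficulty is to use this gain when $d\ge2$, where transfer matrices have unbounded size and no a priori bound on the resolvent is available. We label each site by the dyadic size of $|\phi_x|^2$, truncated at a level $J$, as in a large-field expansion. Proposition~\ref{prop:class} estimates one class of labels on a finite region. The gains from disjoint edges multiply, and the losses, apart from a constant per site, are confined to the boundary of the region. We then grow the region until the gain dominates the loss, which is possible because $\Z^d$ has polynomial volume growth. Each site with the top label contributes a gain proportional to $J$, while the labels around it cost $O(\log J)$. Thus, the sum over classes converges for one fixed $J$, and it suffices to take $N\ge2^J$.

\subsection{Some consequences}

The local estimate gives a Wegner bound in finite volume. In the next three statements, $N\ge N_0$ and $\mu\in\mathcal M_N$.

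\begin{corollary}\label{cor:wegner}
On a torus $\Lambda$ of side $L\ge3$, with $U=0$, every interval $I$ satisfies
$$\E\operatorname{tr}1_I(H_\Lambda)\le C|\Lambda|\bigl(|I|+2^{-cL/\log L}\bigr).$$
\end{corollary}

It also gives, in infinite volume, the diagonal bound that Aizenman and Molchanov \cite{AM} obtain from the continuity of the single-site law.

\begin{corollary}\label{cor:weak}
The Green function $G$ of $H$ on $\Z^d$ satisfies $\PP(|G(0,0;z)|>t)\le C/t$ for all $t>0$ and $\im z>0$. In particular, $\sup_{\im z>0}\E|G(0,0;z)|^a<\infty$ for $0<a<1$.
\end{corollary}

Finally, the background may itself be random.

\begin{corollary}\label{cor:convolution}
For every probability measure $\mu_0$ on $[-R,R]$, the single-site law $\mu_0*\mu$ satisfies the conclusion of Theorem~\ref{thm:main}.
\end{corollary}

Section~\ref{sec:nonconc} proves nonconcentration for products of random shears, and Section~\ref{sec:growth} deduces the estimate for two sites. Section~\ref{sec:class} treats one class of labels. In Section~\ref{sec:sum}, we sum over the classes and prove all the results stated above. Section~\ref{sec:questions} lists some questions.

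\section{Nonconcentration for products of random shears}\label{sec:nonconc}

We show that a long random product of shears rarely maps a given line close to another given line. Throughout this section and the next, $\mu\in\mathcal M_N$ and $N$ is large. Set
$$u_+(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix}\quad\text{and}\quad u_-(a)=\begin{pmatrix}1&0\\-a&1\end{pmatrix}.$$
For a measure $\sigma$ on $\R$, let $\sigma^\pm$ be its image under $u_\pm$. For a measure $\omega$ on a group, let $\check\omega$ be its image under inversion, and write $\mathsf P(\omega)=\int\mathsf P(g)\,d\omega(g)$ for a unitary representation $\mathsf P$. Let $\nu$ be the law of
$$u_-(-V_1)\,u_+(-V_2)\,u_+(V_3)\,u_-(V_4),$$
where the $V_i$ are independent with law $\mu$. Every matrix in the support of $\nu$ has entries in $N^{-3}\Z$ and norm at most $C_0=C_0(R)$. We assume that $N\ge\max\{C_0,4\}$.

\subsection{Exact coincidences}

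\begin{lemma}\label{lem:exact}
Let $c_1=s^2/50$. For all $m\ge1$ and all lines $\xi,\xi'\in\PP^1(\C)$,
$$\nu^{*m}\{g:g\xi=\xi'\}\le N^{-c_1m}.$$
\end{lemma}

\begin{proof}
We first reduce to laws that are well spread among residue classes, and then we show that two opposite shears usually increase the $p$-adic size of a vector. Let $\mathsf P$ be the permutation representation of $\SL_2(\C)$ on $\ell^2(\PP^1(\C))$, with counting measure, and let $T=\mathsf P(\mu^+)\mathsf P(\mu^-)$. The probability in question is a matrix entry of $\mathsf P(\nu)^m=(T^*T)^m$, so it suffices to prove $\|T\|\le N^{-s^2/100}$.

Set $\beta=s/10$, and identify $\mu$ with a measure on $\Z$ by multiplying by $N$. Its atoms have mass at most $KN^{-s}$. Hence, if $q\ge N^{1-s/2}$, every residue class modulo $q$ has mass at most $3RKN^{-s/2}<N^{-4\beta}$. Let $\mu'\le\mu$ have total mass $|\mu'|\ge N^{-\beta}$, and let $q$ be the largest integer in $[1,N^3]$ for which some class modulo $q$ has $\mu'$-mass at least $q^{-\beta}|\mu'|$. Since $q^{-\beta}|\mu'|\ge N^{-4\beta}$, we have $q<N^{1-s/2}$. By maximality, the normalized restriction of $\mu'$ to this class is the law of $r+qn$, where $r$ is fixed and the random integer $n$ satisfies
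\begin{equation}\label{eq:residues}
\PP(n\equiv a\bmod k)\le k^{-\beta}\quad\text{for all }a\text{ and all }1\le k\le N^2.
\end{equation}
We remove this class and repeat. Starting from $\mu'=\mu$, we write $\mu$ as a measure of mass less than $N^{-\beta}$ plus a combination of such laws with positive weights of sum at most one.

The constants $r$ contribute unitary factors at the two ends of $T$. Therefore, $\|T\|\le2N^{-\beta}+\max\|T'\|$, where $T'$ is the average of $\mathsf P(u_+(qn/N)u_-(q'n'/N))$, the integers $q,q'$ are less than $N^{1-s/2}$, and $n,n'$ are independent and satisfy \eqref{eq:residues}. After conjugating by a diagonal matrix, we may assume that
$$T'=\E\,\mathsf P\bigl(u_+(\theta n)u_-(\theta n')\bigr),\quad\text{where }\theta=\frac{\sqrt{qq'}}{N}.$$
Let $Q$ be the denominator of $\theta^2$ in lowest terms. Since $\theta^2\le N^{-s}$, we have $N^s\le Q\le N^2$. For each prime $p\mid Q$, extend $|\cdot|_p$ to an ultrametric absolute value on $\C$, and set $\|x\|_p=\max\{|x_1|_p,|x_2|_p\}$ and $\theta_p=|\theta|_p>1$. Then $\prod_{p\mid Q}\theta_p=Q^{1/2}$.

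Fix $0\ne x\in\C^2$ and consider one shear, $y=(x_1\pm\theta nx_2,x_2)$. The ultrametric inequality gives
\begin{equation}\label{eq:oneshear}
\|y\|_p=\frac{\max\{|x_1|_p,\theta_p|x_2|_p\}}{D_p},\qquad
D_p=\begin{cases}1&\text{if }|x_1|_p>\theta_p|x_2|_p,\\[2pt]
\min\bigl\{\theta_p,\bigl|\tfrac{x_1}{\theta x_2}\pm n\bigr|_p^{-1}\bigr\}&\text{otherwise,}\end{cases}
\end{equation}
and $1\le D_p\le\theta_p$. Let $j_p$ be the least integer with $D_p\le p^{j_p}$, and let $k(n)=\prod_{p\mid Q}p^{j_p}$, a divisor of $Q$. If $j_p\ge1$, then $|\frac{x_1}{\theta x_2}\pm n|_p<p^{1-j_p}$, which determines $n$ modulo $p^{j_p}$. Thus, the set $\{n:k(n)=k\}$ lies in a single class modulo $k$. Writing $D=\prod_{p\mid Q}D_p\le k(n)$, we deduce from \eqref{eq:residues} that
\begin{equation}\label{eq:defect}
\E D^\beta\le\operatorname{div}(Q),
\end{equation}
where $\operatorname{div}(Q)$ is the number of divisors of $Q$.

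Now apply the opposite shear, $y'=(y_1,y_2\pm\theta n'y_1)$, and let $D'_p$ be the corresponding quantities, so that $\|y'\|_p=\max\{\theta_p|y_1|_p,|y_2|_p\}/D'_p$. If $|y_1|_p\ge|y_2|_p$, the numerator equals $\theta_p\|y\|_p$. If $|y_1|_p<|y_2|_p$, then \eqref{eq:oneshear} shows that $D_p=\theta_p$, and the numerator is at least $\|y\|_p=\theta_p\|y\|_p/D_p$. Since $\|y\|_p\ge\|x\|_p/D_p$, in both cases
\begin{equation}\label{eq:twoshears}
\|y'\|_p\ge\frac{\theta_p\|x\|_p}{D_p^2D_p'}.
\end{equation}
For $\xi=\C x$, define
$$c(g,\xi)=\prod_{p\mid Q}\Bigl(\frac{\|x\|_p}{\|gx\|_p}\Bigr)^{\beta/2},\quad\text{so that}\quad c(gh,\xi)=c(g,h\xi)\,c(h,\xi).$$
Let $g$ be a product of two opposite shears as above, in either order and with any signs. By \eqref{eq:twoshears}, $c(g,\xi)\le Q^{-\beta/4}D^\beta(D')^\beta$. Applying \eqref{eq:defect} twice and using the divisor bound, we get $\E c(g,\xi)\le Q^{-\beta/4}\operatorname{div}(Q)^2\le Q^{-\beta/8}$ for every $\xi$.

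Finally, $(T')^*T'=\E\,\mathsf P(g)$, where $g$ is a product of two independent such pairs and has a symmetric law. Thus, $\E c(g,\xi)\le Q^{-\beta/4}$. Since $c(g^{-1},g\xi)=c(g,\xi)^{-1}$, every $f\in\ell^2(\PP^1(\C))$ satisfies
$$\|T'f\|^2\le\frac12\sum_\xi\E\bigl[|f(\xi)|^2c(g,\xi)+|f(g\xi)|^2c(g^{-1},g\xi)\bigr]=\sum_\xi|f(\xi)|^2\,\E c(g,\xi).$$
Hence, $\|T'\|\le Q^{-\beta/8}\le N^{-s^2/80}$, and $\|T\|\le2N^{-s/10}+N^{-s^2/80}\le N^{-s^2/100}$.
\end{proof}

\subsection{Approximate coincidences}

For unit vectors $v,w\in\C^2$ and $\rho>0$, set
$$Z(v,w,\rho)=\{g\in\SL_2(\R):|\det(gv,w)|\le\rho\}.$$

\begin{proposition}\label{prop:nonconc}
Let $\kappa=c_1/200$. For all $n\ge1$, all $\rho\ge N^{-n}$ and all unit vectors $v,w$,
$$\nu^{*n}(Z(v,w,\rho))\le C^n\rho^\kappa.$$
\end{proposition}

\begin{proof}
We use the Frostman condition at coarse scales and Lemma~\ref{lem:exact} at fine scales.

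Let $p$ be an affine function of each of $k$ independent variables with law $\mu$, and suppose that one of its coefficients has modulus at least one. We claim that $\PP(|p|<\varrho^k)\le C_k(\varrho+N^{-1})^s$ for $0<\varrho<\frac12$. This is clear for $k=0$. Write $p=p_0+V_kp_1$. By induction, $\max\{|p_0|,|p_1|\}\ge\varrho^{k-1}$ outside an event of acceptable probability. If $|p_1|$ is at least this maximum divided by $2R$, the condition $|p|<\varrho^k$ confines $V_k$ to an interval of length $4R\varrho$, and \eqref{eq:frostman} applies. Otherwise, $|p|\ge\frac12\varrho^{k-1}>\varrho^k$. This proves the claim.

For fixed $V_2$, the function $\det(u_-(-V_1)u_+(V_3-V_2)u_-(V_4)v,w)$ is such a polynomial in three variables. It does not vanish identically, since the matrices $u_-(a)u_+(b)u_-(a')$ span $M_2(\C)$. By compactness, its largest coefficient is bounded below uniformly in $v$, $w$ and $V_2\in[-R,R]$. Therefore,
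\begin{equation}\label{eq:coarse}
\nu(Z(v,w,\rho))\le C(\rho^{1/3}+N^{-1})^s.
\end{equation}

Next, we show that
\begin{equation}\label{eq:fine}
\nu^{*m}(Z(v,w,\rho))\le N^{-c_1m}\quad\text{if }m\ge1\text{ and }\rho\le N^{-100m}.
\end{equation}
Let $\mathcal Z$ be the intersection of $Z(v,w,\rho)$ with the support of $\nu^{*m}$, which we may assume nonempty. Let $\mathcal A\subset M_2(\C)$ be the algebra generated by the matrices $g^{-1}g'$ with $g,g'\in\mathcal Z$. The identity is one of these generators, and the span of the products of $j$ generators grows strictly with $j$ until it stabilizes. Thus, $\mathcal A$ is spanned by products $h$ of three generators. Such a product has entries in $N^{-18m}\Z$ and norm at most $N^{6m}$.

Choose $k_1,k_2\in\mathrm{SU}(2)$ with first columns $v$ and $w$. For $g\in\mathcal Z$, the matrix $k_2^{-1}gk_1$ and its inverse have norm at most $N^m$ and lower left entry at most $\rho$ in modulus. The matrix $k_1^{-1}hk_1$ is a product of six such matrices, so its lower left entry has modulus at most $32N^{5m}\rho$. Given four products $h$, the $4\times4$ determinant formed by their entries is unchanged by this conjugation, and its modulus is at most
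$$24\cdot32\,N^{23m}\rho<N^{-72m}.$$
It belongs to $N^{-72m}\Z$, so it vanishes. Hence, $\mathcal A\ne M_2(\C)$, and by Burnside's theorem, $\mathcal A$ preserves a line $\xi$. All elements of $\mathcal Z$ map $\xi$ to the same line, and \eqref{eq:fine} follows from Lemma~\ref{lem:exact}.

To finish, set $\rho'=C_0^n\rho$. We may assume that $\rho'<1$. Since $\det(g'gv,w)=\det(gv,(g')^{-1}w)$, conditioning on the first $n-m$ factors gives
$$\nu^{*n}(Z(v,w,\rho))\le\sup_{w'}\nu^{*m}(Z(v,w',\rho'))\quad\text{for }1\le m\le n.$$
If $\rho'>N^{-100}$, we take $m=1$, and \eqref{eq:coarse} gives the bound $C(\rho')^{s/100}$. Otherwise, we take the largest $m$ with $\rho'\le N^{-100m}$. Then $m\le n$ and $\rho'>N^{-200m}$, and \eqref{eq:fine} gives the bound $(\rho')^{c_1/200}$.
\end{proof}

\section{Entropy growth and an uncertainty principle}\label{sec:growth}

In this section, we prove the estimate for two adjacent sites. Let $d\phi$ be Lebesgue measure on $\C$ divided by $\pi$, let $\mathcal H=L^2(\C,d\phi)$, and let
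$$\mathcal Ff(\psi)=\int e^{-i(\bar\phi\psi+\bar\psi\phi)}f(\phi)\,d\phi,$$
which is a unitary operator with a symmetric kernel. For a measure $\sigma$ on $\R$, set $M_\sigma(\phi)=\int e^{-ia|\phi|^2}d\sigma(a)$. Functions of $\phi$ act on $\mathcal H$ by multiplication.

\begin{proposition}\label{prop:up}
There are $\tau=\tau(s)\in(0,\frac1{16}]$ and $C$ such that, for all measures $0\le\sigma_1,\sigma_2\le\mu$ and all $1\le t\le N$,
$$\bigl\|M_{\sigma_1}\mathcal FM_{\sigma_2}1_{\{|\phi|^2\ge t\}}\bigr\|\le Ct^{-4\tau}.$$
\end{proposition}

\subsection{The oscillator representation and a Fourier estimate}

Identify $\C$ with $\R^2$, let $X$ be the position operator, and let $Y=-\frac i2\nabla$, so that $\mathcal F^{-1}|X|^2\mathcal F=|Y|^2$. The formulas
$$\varpi(u_-(a))=e^{-ia|X|^2}\quad\text{and}\quad\varpi(u_+(a))=e^{-ia|Y|^2}$$
define a unitary representation of $\SL_2(\R)$ on $\mathcal H$, the tensor square of the metaplectic representation \cite[Chapter~4]{F}. Positive diagonal matrices act by unitary dilations, and conjugation by $\varpi(g)$ acts on the column $(X,Y)$ by the matrix $g$. For the measures in Proposition~\ref{prop:up}, we have
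\begin{equation}\label{eq:sigma}
\mathcal F^{-1}M_{\sigma_1}\mathcal FM_{\sigma_2}=\varpi(\sigma),\quad\text{where }\sigma=\sigma_1^+*\sigma_2^-\text{ and }\check\sigma*\sigma\le\nu.
\end{equation}
The harmonic oscillator $\Omega=|X|^2+|Y|^2$ has spectrum $\{1,2,\dots\}$. Let $\Pi_k$, for $k\ge0$, be its spectral projection onto $[2^k,2^{k+1})$. Since $\|\Omega^{1/2}f\|^2=\|Xf\|^2+\|Yf\|^2$, we have $\|\Omega^{1/2}\varpi(g)f\|\le\|g\|\|\Omega^{1/2}f\|$. Applying this to $g$ and $g^{-1}$ gives
\begin{equation}\label{eq:orth}
\|\Pi_{k'}\varpi(g)\Pi_k\|\le2\|g\|\,2^{-|k-k'|/2}.
\end{equation}
We fix a small neighborhood $\mathcal U$ of the identity, on which we identify $\SL_2(\R)$ with $\mathrm{PSL}_2(\R)$. Distances are measured by the Hilbert--Schmidt norm in the adjoint representation, and $P_\delta$ is the normalized indicator function of the $\delta$-ball around the identity.

\begin{lemma}\label{lem:fourier}
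Let $t=2^k$ and let $f$ be a unit vector in the range of $\Pi_k$. Then
$$\int_{\mathcal U}|\langle f,\varpi(g)f\rangle|^2dg\le\frac Ct\quad\text{and}\quad\|\varpi(g)f-f\|\le Ct\operatorname{dist}(g,1)\text{ for }g\in\mathcal U.$$
\end{lemma}

\begin{proof}
The Lie algebra acts through $|X|^2$, $|Y|^2$ and $X\cdot Y+Y\cdot X$. Each of these is bounded relative to $\Omega$, which proves the second assertion.

For the first, let $f_0=\Omega^{-1}f$ and write $f=f_1+f_2$ with $f_1=|X|^2f_0$ and $f_2=|Y|^2f_0$. On $\mathcal U$, we use the coordinates $g=u_+(b)\operatorname{diag}(y,y^{-1})u_-(a)$, in which Haar measure is comparable to $db\,da\,dy/y$ and $b$ is bounded. In the variable $r=|\phi|^2$, we have $\mathcal H=L^2((0,\infty),dr;L^2(S^1))$. Fix $b$ and let $f'=\varpi(u_+(-b))f$. Then
$$\langle f,\varpi(g)f_1\rangle=\int_0^\infty e^{-iar}\langle yf'(y^2r),f_1(r)\rangle_{L^2(S^1)}\,dr.$$
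By Plancherel's theorem in $a$, the integral of its squared modulus against $da\,dy/y$ is at most
$$2\pi\int_0^\infty\|f_1(r)\|^2\int_0^\infty y^2\|f'(y^2r)\|^2\,\frac{dy}y\,dr=\pi\int_0^\infty\|f_1(r)\|^2\,\frac{dr}r=\pi\|Xf_0\|^2\le\frac\pi t.$$
Conjugation by $\mathcal F$ interchanges $|X|^2$ with $|Y|^2$ and $u_-$ with $u_+$, so the same calculation in the opposite coordinates bounds the contribution of $f_2$.
\end{proof}

\subsection{Iteration of the growth estimate}

The following theorem is our only input from additive combinatorics. It is the special case, for measures supported near the identity, of the flattening lemma of Boutonnet, Ioana and Salehi Golsefidy \cite[Lemma~4.1]{BISG}, which builds on \cite{BG,BY,BdS}.

\begin{theorem}\label{thm:flattening}
Given $a,\kappa>0$, there is $\gamma>0$ such that the following holds for all sufficiently small $\delta>0$. Let $\omega$ be a symmetric probability measure on $\mathcal U$ with $\|\omega*P_\delta\|_2\ge\delta^{-a}$. Suppose that, for every $\rho\ge\delta$, the $\rho$-neighborhood of each proper closed connected subgroup has $\omega*\omega$-measure at most $\delta^{-\gamma}\rho^\kappa$. Then
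$$\|\omega*\omega*P_\delta\|_2\le\delta^\gamma\|\omega*P_\delta\|_2.$$
\end{theorem}

In terms of entropy, multiplying two independent copies increases the collision entropy at scale $\delta$ by $2\gamma\log\frac1\delta$, unless that entropy is already close to maximal.

\begin{lemma}\label{lem:shell}
There is $\tau_1=\tau_1(s)\in(0,1]$ such that the measure $\sigma$ in \eqref{eq:sigma} satisfies
$$\|\varpi(\sigma)\Pi_k\|\le C\min\{2^k,N\}^{-\tau_1}\quad\text{for all }k\ge0.$$
\end{lemma}

\begin{proof}
We pass to a convolution power that is nonconcentrated down to the relevant scale, restrict it to one small cell, and iterate Theorem~\ref{thm:flattening} until Lemma~\ref{lem:fourier} applies.

Let $\gamma$ be given by Theorem~\ref{thm:flattening} with $a=\frac18$ and with $\kappa$ from Proposition~\ref{prop:nonconc}. Set $j_0=\lceil2/\gamma\rceil$, and choose $\tau_1$ with $9\tau_1\le\gamma$ and $12\cdot2^{j_0}\tau_1\le\frac1{16}$. Choose a neighborhood $\mathcal U_1$ of the identity with $(\mathcal U_1^{-1}\mathcal U_1)^{2^{j_0}+1}\subset\mathcal U$. Let
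$$t=2^k,\qquad\delta=t^{-2},\qquad\Theta=\min\{t,N\},$$
and let $n$ be the least positive integer with $N^{-n}\le\delta$. Then $\Theta^n\le\delta^{-2}$. Indeed, this is clear for $n=1$, and otherwise $N^n\le N^{2(n-1)}<\delta^{-2}$. Since $\|\varpi(\sigma)\|\le1$, we may assume that $\Theta$ is large. Each constant $C$ below then satisfies $C^n\le\Theta^{\tau_1n}\le\delta^{-2\tau_1}$.

Suppose, for a contradiction, that $\|\varpi(\sigma)f\|\ge\Theta^{-\tau_1}$ for a unit vector $f$ in the range of $\Pi_k$. The measure $\omega_0=(\check\sigma*\sigma)^{*n}$ is at most $\nu^{*n}$, and the spectral theorem and Jensen's inequality give
$$\|\varpi(\omega_0)f\|\ge\langle f,\varpi(\omega_0)f\rangle\ge\Theta^{-2\tau_1n}\ge\delta^{4\tau_1}.$$
The support of $\omega_0$ lies in $\{\|g\|\le C_0^n\}$. By a volume count, this set is covered by $C^n$ left translates of $\mathcal U_1$. Hence, some restriction $\omega_1$ of $\omega_0$ to a subset of one translate satisfies $\|\varpi(\omega_1)f\|\ge\delta^{6\tau_1}$. In particular, its mass $|\omega_1|$ lies between $\delta^{6\tau_1}$ and one. The measure $\omega=|\omega_1|^{-2}\check\omega_1*\omega_1$ is a symmetric probability measure on $\mathcal U_1^{-1}\mathcal U_1$, the operator $\varpi(\omega)$ is positive, and $\langle f,\varpi(\omega)f\rangle\ge\delta^{12\tau_1}$. By Jensen's inequality again,
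\begin{equation}\label{eq:lower}
\langle f,\varpi(\omega^{*2^j})f\rangle\ge\delta^{1/16}=t^{-1/8}\quad\text{for }0\le j\le j_0.
\end{equation}

We check that the restriction preserves nonconcentration. For $g$ in the support of $\omega_1$, we have $\det(g^{-1}hv,w)=\det(hv,gw)$ and $|gw|\ge C_0^{-n}$. Thus, Proposition~\ref{prop:nonconc} gives
$$\omega(Z(v,w,\rho))\le|\omega_1|^{-1}C^n\rho^\kappa\le\delta^{-8\tau_1}\rho^\kappa\quad\text{for }\rho\ge\delta.$$
Conditioning on all factors but the last, we obtain the same bound, up to a constant, for the first $2^{j_0+1}$ convolution powers of $\omega$. A proper closed connected subgroup is solvable, so by Lie's theorem it preserves a line $\C v$. For $\rho\le1$, its $\rho$-neighborhood meets any fixed compact set inside $Z(v,v,C\rho)$. Since $9\tau_1\le\gamma$, the subgroup hypothesis of Theorem~\ref{thm:flattening} holds for $\omega^{*2^j}$ whenever $j\le j_0$.

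Initially, $\|\omega*P_\delta\|_2\le C\delta^{-3/2}$, and $j_0\gamma\ge2$. Repeated application of Theorem~\ref{thm:flattening} therefore produces $j\le j_0$ with $\|\omega^{*2^j}*P_\delta\|_2\le\delta^{-1/8}=t^{1/4}$. By Lemma~\ref{lem:fourier} and the Cauchy--Schwarz inequality,
$$\langle f,\varpi(\omega^{*2^j})f\rangle\le|\langle f,\varpi(\omega^{*2^j}*P_\delta)f\rangle|+Ct\delta\le Ct^{-1/4}.$$
This contradicts \eqref{eq:lower} for large $t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:up}}

\begin{proof}
The bound in Lemma~\ref{lem:shell} stops improving when $2^k>N$, so we sum the shells by almost orthogonality. Choose $k_0\ge0$ with $2^{k_0}\le t^{1/2}<2^{k_0+1}$, and let $\Pi=\sum_{k\ge k_0}\Pi_k$. For $k\ge k_0$, the geometric mean of Lemma~\ref{lem:shell} and \eqref{eq:orth} gives
$$\|\Pi_{k'}\varpi(\sigma)\Pi_k\|\le Ct^{-\tau_1/4}2^{-|k-k'|/4}.$$
By Schur's test, $\|\varpi(\sigma)\Pi\|\le Ct^{-\tau_1/4}$. Since $|X|^2\le\Omega$, we also have
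$$\bigl\|(1-\Pi)1_{\{|\phi|^2\ge t\}}\bigr\|\le(2^{k_0}/t)^{1/2}\le t^{-1/4}.$$
In view of \eqref{eq:sigma}, the proposition follows with $\tau=\tau_1/16$.
\end{proof}

\section{The Green function on one class of labels}\label{sec:class}

We now work under the hypotheses of Theorem~\ref{thm:local}, with the center $x$ moved to the origin. Write $z=E+i\eta$ and $\mathsf H=H_\Lambda-z$. We assume that $|E|\le2R+2d+1$, since otherwise $\|\mathsf H^{-1}\|\le1$ and there is nothing to prove. Inner products are antilinear in the first argument.

\subsection{Gaussian integrals and labels}

Let $\Delta$ be the determinant of $\mathsf H$ with the row and the column of the origin deleted. Since $\im\mathsf H\le-\eta$, Cramer's rule and the complex Gaussian integral give
\begin{equation}\label{eq:gauss}
G_\Lambda(0,0;z)=\frac{\Delta}{\det\mathsf H}=i^{|\Lambda|}\Delta\int_{\C^\Lambda}e^{-i\langle\phi,\mathsf H\phi\rangle}d\phi.
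\end{equation}
Let $J\ge1$ be an integer with $2^J\le N$. For $t\ge0$, define
$$\chi_0(t)=e^{-t},\qquad\chi_j(t)=e^{-2^{-j}t}-e^{-2^{1-j}t}\ \ (0<j<J),\qquad\chi_J(t)=1-e^{-2^{1-J}t}.$$
These functions are nonnegative and add up to one, and $\chi_j(t)\le2^{1-j}t$ for $j\ge1$. Splitting at $|\phi|^2=2^{j/2}$ and applying Proposition~\ref{prop:up}, we obtain
\begin{equation}\label{eq:edge}
\|M_{\sigma_1}\mathcal FM_{\sigma_2}\chi_j(|\phi|^2)\|\le C2^{-2\tau j}\quad\text{for }0\le j\le J,
\end{equation}
with $C$ independent of $J$. By transposition, the same bound holds with $\chi_j$ on the left.

For a finite set $S\ni0$, write $S^k=\bigcup_{x\in S}B_k(x)$. A \emph{class} is a pair $(S,h)$ with $S^3\subset B_r(0)$ and $h:S^3\to\{0,\dots,J\}$. Its contribution to \eqref{eq:gauss} is
$$F(S,h)=i^{|\Lambda|}\Delta\int_{\C^\Lambda}e^{-i\langle\phi,\mathsf H\phi\rangle}\prod_{x\in S^3}\chi_{h(x)}(|\phi_x|^2)\,d\phi.$$
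We set $b_x=2^{h(x)}$ if $h(x)<J$ and $b_x=\eta^{-1}$ if $h(x)=J$. In both cases,
\begin{equation}\label{eq:b}
b_x\ge1\quad\text{and}\quad\int_\C\chi_{h(x)}(|\phi|^2)e^{-\eta|\phi|^2}d\phi=\int_0^\infty\chi_{h(x)}(t)e^{-\eta t}dt\le b_x.
\end{equation}

\subsection{Gain in the interior and loss at the boundary}

\begin{proposition}\label{prop:class}
There is $C_1\ge1$, independent of $J$, $N$ and $\eta$, such that every class satisfies
$$\bigl|\E[F(S,h)\mid V_y,\ y\notin S^2]\bigr|\le C_1^{|S^3|}\prod_{x\in S^3\setminus S}b_x\prod_{x\in S}2^{-\tau h(x)}.$$
\end{proposition}

\begin{proof}
The three layers around $S$ have different roles. The layer $S^3\setminus S^2$ controls the determinant, the field on $S^2\setminus S^1$ is frozen, and $S^1\setminus S$ provides the end vectors for a product of transfer operators. All integrals below converge absolutely because $\eta>0$.

We first integrate over $O=\Lambda\setminus S^2$. For $x\in S^3\setminus S^2$, the function $\chi_{h(x)}(t)$ is a sum of at most two terms $\pm e^{-w_xt}$, with $0\le w_x\le1$ and $w_x+\eta\ge b_x^{-1}$. Expanding gives at most $2^{|S^3|}$ terms, and we fix one of them. Extend $w$ by zero, and let $\mathsf H_O$ be the restriction of $\mathsf H-iw$ to $O$. The integral over $\C^O$ is Gaussian, and our term equals, up to a factor of modulus one,
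\begin{equation}\label{eq:schur}
\frac{\Delta}{\det\mathsf H_O}\int_{\C^{S^2}}e^{i\langle\phi,\Gamma\phi\rangle}e^{-i\langle\phi,\mathsf H_{S^2}\phi\rangle}\prod_{x\in S^2}\chi_{h(x)}(|\phi_x|^2)\,d\phi.
\end{equation}
Here $\mathsf H_{S^2}$ is the restriction of $\mathsf H$, and $\Gamma=A_{S^2,O}\mathsf H_O^{-1}A_{O,S^2}$. Since $\im\mathsf H_O<0$, we have $|e^{i\langle\phi,\Gamma\phi\rangle}|\le1$. This factor involves only the field on $S^2\setminus S^1$, and neither $\Gamma$ nor $\mathsf H_O$ depends on the potential in $S^2$.

Next, we regard $p=\Delta/\det\mathsf H_O$ as a function of $(V_x)_{x\in S^2}$ and show that
\begin{equation}\label{eq:det}
|p|\le C^{|S^3|}\prod_{x\in S^3\setminus S^2}b_x\quad\text{on }[-2R,2R]^{S^2}.
\end{equation}
On $\Lambda\setminus\{0\}$, write $\mathsf H=(1\oplus\mathsf H_O)+\mathsf B$, where $1$ is the identity on $S^2\setminus\{0\}$. The matrix $\mathsf B$ has norm at most $C$, and its nonzero rows and columns lie in $S^3\setminus\{0\}$. If $\mathsf G$ is the compression of $1\oplus\mathsf H_O^{-1}$ to $S^3\setminus\{0\}$, the Cauchy--Binet formula gives
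\begin{equation}\label{eq:binet}
p=\det(1+\mathsf B\mathsf G)=\sum_{|I|=|I'|}\det\mathsf B_{I,I'}\det\mathsf G_{I',I},
\end{equation}
where $I$ and $I'$ range over subsets of $S^3\setminus\{0\}$. Let $W$ be multiplication by $b_x^{-1}$ on $S^3\setminus S^2$ and by zero on the rest of $O$. Then $-\im\mathsf H_O\ge W$, so $u=\mathsf H_O^{-1}W^{1/2}f$ satisfies
$$\|W^{1/2}u\|^2\le|\langle u,\mathsf H_Ou\rangle|\le\|W^{1/2}u\|\,\|f\|.$$
Hence, $W^{1/2}\mathsf H_O^{-1}W^{1/2}$ is a contraction. The minors of a contraction have modulus at most one and $b_x\ge1$, so every minor of $\mathsf G$ is bounded by $\prod_{x\in S^3\setminus S^2}b_x$. The sum \eqref{eq:binet} has at most $4^{|S^3|}$ terms, and \eqref{eq:det} follows.

The function $p$ is affine in each variable, so
$$p(V)=\sum_{\varepsilon\in\{\pm1\}^{S^2}}p(2R\varepsilon)\prod_{x\in S^2}\frac{2R+\varepsilon_xV_x}{4R}.$$
We fix $\varepsilon$ and define $d\sigma_x(a)=\frac{2R+\varepsilon_xa}{4R}\,d\mu(a)$, so that $0\le\sigma_x\le\mu$. The expectation over the potential in $S^2$ now factorizes. Apart from the coefficient $p(2R\varepsilon)$, it turns \eqref{eq:schur} into
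$$\int_{\C^{S^2}}e^{i\langle\phi,\Gamma\phi\rangle}e^{-i\langle\phi,A\phi\rangle}\prod_{x\in S^2}M_{\sigma_x}(\phi_x)\,\chi_{h(x)}(|\phi_x|^2)\,e^{-i(U_x-z)|\phi_x|^2}\,d\phi.$$
The last exponential has modulus at most $e^{-\eta|\phi_x|^2}$. By \eqref{eq:b}, the integration over the field on $S^2\setminus S^1$ costs at most $\prod_{x\in S^2\setminus S^1}b_x$. We freeze this field. It remains to bound the integral over $\C^{S^1}$, uniformly in the frozen values, by
\begin{equation}\label{eq:target}
C^{|S^1|}\prod_{x\in S^1\setminus S}b_x\prod_{x\in S}2^{-\tau h(x)}.
\end{equation}

Let $e_1$ be the first coordinate vector, and let $\Sigma_k=\{x\in S^1:x_1=k\}$. Call $x\in S^1$ an \emph{endpoint} if $x+e_1$ or $x-e_1$ is not in $S^1$. Endpoints lie outside $S$. Only one of the two neighbors can be missing, because $S^1$ is a union of cubes of side three. For an endpoint $x$, let $f_x(\phi)=\chi_{h(x)}(|\phi|^2)e^{-\eta|\phi|^2}$, so that $\|f_x\|\le b_x^{1/2}$ by \eqref{eq:b}. Define
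$$\mathcal T_k:\mathcal H^{\otimes\Sigma_k}\to\mathcal H^{\otimes\Sigma_{k+1}}$$
as a tensor product over the pairs $\{x,x+e_1\}$ with $x_1=k$ that meet $S^1$. The factor is $\mathcal F$ if both sites lie in $S^1$, the functional $f\mapsto\int ff_x\,d\phi$ if only $x$ does, and the vector $f_{x+e_1}$ if only $x+e_1$ does. An empty tensor product is $\C$.

The operators $\mathcal T_k$ account for the edges of $S^1$ parallel to $e_1$ and for the functions $f_x$. Every other factor of the integrand depends on the field in a single slice $\Sigma_k$ and has modulus at most one. This includes the edges inside a slice and the edges leading to frozen sites. Thus, our integral is the composition of the operators $\mathcal T_k$, alternating with multiplication operators of norm at most one.

From these multiplication operators, we extract the factors $n_x=M_{\sigma_x}\chi_{h(x)}$ for $x\in S$ and $n_x=M_{\sigma_x}$ for $x\in S^1\setminus S$. Multiplication operators on one slice commute, so we may place these factors next to the operators $\mathcal T_k$ with $k$ even, forming the blocks
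$$\Bigl(\bigotimes_{x\in\Sigma_{k+1}}n_x\Bigr)\mathcal T_k\Bigl(\bigotimes_{x\in\Sigma_k}n_x\Bigr).$$
Each block is a tensor product, and an edge $\{x,x+e_1\}\subset S^1$ contributes the factor $n_{x+e_1}\mathcal Fn_x$. This factor is a contraction, and by \eqref{eq:edge} its norm is at most $C2^{-2\tau h(y)}$ for each end $y$ of the edge that lies in $S$. Its norm is therefore at most $C\prod_y2^{-\tau h(y)}$, where the product is over those ends. Every site of $S$ belongs to exactly one such edge with $k$ even. All remaining factors are contractions, except for one factor of norm at most $b_x^{1/2}$ for each endpoint. This proves \eqref{eq:target}. Combining it with \eqref{eq:det} and summing over $w$ and $\varepsilon$ proves the proposition.
\end{proof}

\section{Summation over classes}\label{sec:sum}

We construct a partition of unity by classes on which the gain in Proposition~\ref{prop:class} exceeds the loss. For a function $h$ and a finite set $S$, write $h(S)=\sum_{x\in S}h(x)$.

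\subsection{An exploration of the labels}

\begin{lemma}\label{lem:explore}
There are constants $M$ and $C$, depending only on $d$ and $\tau$, with the following property. For all $J\ge1$ and $\ell\ge1$, there is a finite family $\mathcal E$ of pairs $(S,h)$, with $0\in S$, $S^3\subset B_{C\ell\log(2\ell)}(0)$ and $h:S^3\to\{0,\dots,J\}$, such that every labeling $\Z^d\to\{0,\dots,J\}$ extends $h$ for exactly one $(S,h)\in\mathcal E$. Moreover, if $T$ and $m$ are the numbers of sites with label $J$ in $S$ and in $S^3\setminus S$, respectively, then
\begin{equation}\label{eq:explore}
|S^3|\le7^d+MT,\qquad h(S^3\setminus S)\le7^dJ+\frac\tau4h(S),\qquad m\ell\le T.
\end{equation}
\end{lemma}

\begin{proof}
Given a labeling $h$, we grow $S$ by a deterministic procedure that reads only the labels in the current set $S^3$. Initially $S=\{0\}$, and the first two inequalities in \eqref{eq:explore} hold.

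A \emph{step} starts from a site $x\in S^3\setminus S$ with $h(x)=J$. It finds the least $\rho\in\{0,3,6,\dots\}$ such that
\begin{equation}\label{eq:ball}
h\bigl(B_{\rho+3}(x)\setminus(B_\rho(x)\cup S)\bigr)\le\frac\tau4\,h\bigl(B_\rho(x)\setminus S\bigr),
\end{equation}
and replaces $S$ by $S\cup B_\rho(x)$. The search reads only labels in $B_{\rho+3}(x)$, which is contained in the new set $S^3$. If \eqref{eq:ball} fails for the first $k$ radii, then
$$(1+\tau/4)^kJ\le h(B_{3k}(x)\setminus S)\le(6k+1)^dJ.$$
Hence, $\rho\le\rho_0$ for a constant $\rho_0=\rho_0(d,\tau)$. A step increases $T$ by at least one and $|S^3|$ by at most $M=(2\rho_0+7)^d$. Every site that enters $S^3\setminus S$ belongs to the set on the left of \eqref{eq:ball}, while $h(S)$ increases by $h(B_\rho(x)\setminus S)$. Thus, a step preserves the first two inequalities in \eqref{eq:explore}.

We arrange the steps in \emph{rounds}. If $m\ell\le T$ at the start of a round, we stop. Otherwise, we list the $m$ sites of $S^3\setminus S$ with label $J$ in lexicographic order, and we perform a step from each one that has not yet been absorbed into $S$. The round increases $T$ by at least $m>T/\ell$. Therefore, $T\ge1$ after the first round, and each later round multiplies $T$ by at least $1+1/\ell\ge2^{1/\ell}$. After $k$ rounds, $S\subset B_{k(\rho_0+3)}(0)$, so
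$$2^{(k-1)/\ell}\le T\le(2k(\rho_0+3)+1)^d.$$
This forces $k\le C\ell\log(2\ell)$. The procedure stops within the required cube, and its output $(S,h|_{S^3})$ satisfies \eqref{eq:explore}.

Let $\mathcal E$ be the family of all outputs. A labeling that extends a given output leads to the same run of the procedure, and hence to that output. This proves the uniqueness assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\begin{proof}
Let $C_1$ and $M$ be the constants in Proposition~\ref{prop:class} and Lemma~\ref{lem:explore}. They do not depend on $J$, so we can fix $J$ with
\begin{equation}\label{eq:J}
M\log(C_1(J+1))+2\le\frac34\tau J.
\end{equation}
Choose $N_0\ge2^J$ large enough for Sections~\ref{sec:nonconc} and~\ref{sec:growth}. Let $\mathcal E$ be given by Lemma~\ref{lem:explore} with $\ell=\log\frac2\eta$, and take the constant in the definition of $r$ to be at least the one in that lemma.

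For a fixed field $\phi$, choose independent random labels, giving $x\in B_r(0)$ the label $j$ with probability $\chi_j(|\phi_x|^2)$. Exactly one member of $\mathcal E$ occurs, so
$$\sum_{(S,h)\in\mathcal E}\ \prod_{x\in S^3}\chi_{h(x)}(|\phi_x|^2)=1.$$
By \eqref{eq:gauss}, $G_\Lambda(0,0;z)=\sum_{\mathcal E}F(S,h)$. Using uniformly distributed labels instead, we get $\sum_{\mathcal E}(J+1)^{-|S^3|}=1$. Hence, at most $(J+1)^{7^d+MT}$ members of $\mathcal E$ have a given value of $T$.

For each of them, \eqref{eq:explore} gives
$$\log\prod_{x\in S^3\setminus S}b_x\le h(S^3\setminus S)+m\ell\le7^dJ+\frac\tau4h(S)+T,$$
and $h(S)\ge JT$. By Proposition~\ref{prop:class} and \eqref{eq:J}, the left-hand side of \eqref{eq:local} is at most
$$\sum_{T\ge0}\bigl(C_1(J+1)\bigr)^{7^d+MT}\,2^{7^dJ+T-\frac34\tau JT}\le\bigl(2^JC_1(J+1)\bigr)^{7^d}\sum_{T\ge0}2^{-T}.$$
The right-hand side depends only on $d,s,K,R$.
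\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:convolution}]
Let $U$ be as in Theorem~\ref{thm:local}, but defined on $\Z^d$, and let $G^U$ be the Green function of $A+U+V$. As $\Lambda$ increases to $\Z^d$ through cubes, the operators $H_\Lambda$ converge strongly and their resolvents at $z$ are bounded by $1/\im z$. Hence, $G_\Lambda(0,0;z)\to G^U(0,0;z)$, and dominated convergence gives
\begin{equation}\label{eq:infinite}
|\E G^U(0,0;z)|\le C\quad\text{for all }\im z>0,
\end{equation}
the case $\im z>1$ being trivial. If $I$ is an interval with center $E$ and length at most $\eta$, then
\begin{equation}\label{eq:poisson}
1_I(t)\le2\eta\im\frac1{t-E-i\eta}\quad\text{for all }t\in\R.
\end{equation}
Taking $U=0$ and $\eta=|I|$, and using the spectral theorem, we obtain Theorem~\ref{thm:main}. For Corollary~\ref{cor:convolution}, we take the $U_x$ to be independent of each other and of $V$, with law $\mu_0$, and apply \eqref{eq:infinite} conditionally on $U$.
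\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Let $q$ be the denominator of $\lambda$ and set $N=qn$. The law is supported in $N^{-1}\Z$, and its atoms have mass at most $q/N$. An interval with $|I|\ge N^{-1}$ contains at most $2N|I|$ grid points. Thus, Theorem~\ref{thm:main} applies with $s=1$, $K=2q$ and $R=\max\{1,\lambda\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wegner}]
We may assume that $|I|\le1$ and that $L$ is large. Set $\eta=\max\{|I|,2^{-cL/\log L}\}$. If $c$ is small, the radius in Theorem~\ref{thm:local} satisfies $2r+2\le L$. We apply that theorem at every site and use \eqref{eq:poisson}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
We may assume that $t\ge1$. Let $\zeta=G(0,0;z)^{-1}$, so that $\im\zeta<0$, and let $U=-it^{-1}\delta_0$. The rank one resolvent formula gives $G^U(0,0;z)=(\zeta-i/t)^{-1}$. Its imaginary part is always positive, and it is at least $t/4$ when $|\zeta|\le1/t$. The tail bound follows from \eqref{eq:infinite} and Markov's inequality, and integrating it gives the moment bound.
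\end{proof}

\section{Some open questions}\label{sec:questions}

Condition \eqref{eq:J} requires a large gain from each edge, and this forces the law to have many atoms. Halperin's example shows that such a restriction is real in one dimension, but his argument does not extend to higher dimensions.

\begin{question}
Let $d\ge2$. Does the Anderson--Bernoulli model on $\Z^d$ have a bounded density of states for every nonzero coupling?
\end{question}

The grid $N^{-1}\Z$ is used only in Lemma~\ref{lem:exact} and in \eqref{eq:fine}. Sections~\ref{sec:class} and~\ref{sec:sum} apply to any law on $[-R,R]$ that satisfies \eqref{eq:edge} for a value of $J$ obeying \eqref{eq:J}.

\begin{question}
Does Theorem~\ref{thm:main} hold for all laws on $[-R,R]$ that satisfy \eqref{eq:frostman}, with no arithmetic condition on the support? In particular, does Corollary~\ref{cor:uniform} hold for every real $\lambda>0$?
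\end{question}

\end{document}
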